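\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\spn}{span}

\title[Multiplicity of eigenvalues on surfaces]{Asymptotically sharp bound on the multiplicity of eigenvalues on orientable surfaces of any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a closed orientable surface of genus $g\ge1$, the maximal multiplicity of the $k$th eigenvalue of a Schr\"odinger operator lies between $k+\min\{g,k-1\}$ and $k+100g\log(e+k/g)$. It is therefore asymptotic to $k$, which is half the bound of Besson and Nadirashvili. This was known only for the sphere and plane domains, by work of Chen, Long and Zhang. On non-orientable surfaces we lower the leading term from $2k$ to $3k/2$. The upper bounds also hold for Dirichlet, Neumann and Robin eigenvalues of domains in these surfaces.
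\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $M$ be a closed connected surface and put $\gamma=2-\chi(M)$, so that $\gamma=2g$ if $M$ is orientable of genus $g$. For a smooth metric and a smooth real potential $V$, let
\[
\lambda_1(H)<\lambda_2(H)\le\lambda_3(H)\le\cdots
\]
be the eigenvalues of $H=-\Delta+V$. Set
\[
m_k(H)=\dim\ker(H-\lambda_k(H)),\qquad \overline m_k(M)=\sup m_k(H),
\]
where the supremum runs over all metrics and potentials on $M$.

Cheng \cite{Cheng} was the first to bound $m_k$ in terms of $k$ and the genus. Besson \cite{Besson} and Nadirashvili \cite{Nad} obtained bounds linear in $k$.

\medskip
\noindent{\bf Theorem A.} (\cite{Besson,Nad}; see \cite[Theorem~1.1]{Kok}) \emph{For every $M$ and $k\ge2$, $\overline m_k(M)\le 2k+2\gamma-1$.}
\medskip

The constant term has been lowered in several cases; see \cite{Nad,Ber,BNP} and the account in \cite{BH}. For $k=2$ and $\chi(M)<0$, S\'evennec \cite{Sev} proved $\overline m_2(M)\le\gamma+3$. The coefficient of $k$ was first improved by Chen, Long and Zhang, who settled the case of genus zero.

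\medskip
\noindent{\bf Theorem B.} \cite[Theorems~1.1 and 1.3]{CLZ} \emph{For $k\ge3$, $\overline m_k(\mathbb S^2)=k$. The maximal multiplicity of the $k$th Dirichlet, Neumann or Robin eigenvalue among bounded connected Lipschitz plane domains is also $k$.}
\medskip

To our knowledge, no bound with leading coefficient below $2$ was known on any other closed surface, including the torus. Our main result determines the leading term on all orientable surfaces.

\begin{theorem}\label{thm:main}
Let $M$ be orientable of genus $g\ge1$. For every $k\ge2$,
\begin{equation}\label{eq:main}
k+\min\{g,k-1\}\le\overline m_k(M)\le k+100\,g\log\Bigl(e+\frac kg\Bigr).
\end{equation}
In particular, $\overline m_k(M)/k\to1$ as $k\to\infty$.
\end{theorem}

The lower bound shows that the inequality $m_k\le k$ fails in every positive genus, and that the correction must be at least linear in $g$.

\begin{theorem}\label{thm:non}
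If $M$ is non-orientable, then $\overline m_k(M)\le\frac32k+7\gamma+9$ for every $k$.
\end{theorem}

\begin{cor}\label{cor:dom}
Let $\Omega$ be a connected open subset of a closed Riemannian surface $M$ with $\gamma\ge1$. The upper bound of Theorem~\ref{thm:main} or \ref{thm:non} holds for the multiplicity of the $k$th Dirichlet eigenvalue of $\Omega$. It also holds for Neumann eigenvalues if $\partial\Omega$ is Lipschitz, and for Robin eigenvalues if $\partial\Omega$ is smooth.
\end{cor}

After capping the boundary circles, this applies to compact surfaces with boundary, and the bound does not depend on the number of boundary components. In the orientable case the leading term is again optimal, since for a suitable metric $M$ contains an extremal plane domain of Theorem~B.

\begin{rem}
We do not determine $\overline m_k(M)$ exactly. It remains open whether the logarithm in \eqref{eq:main} can be removed, and whether $3/2$ can be replaced by $1$ in Theorem~\ref{thm:non}. The constant $100$ is not optimized; \eqref{eq:main} improves Theorem~A once $k\ge700g$.
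\end{rem}

\subsection{Ideas of the proofs}
Shift the eigenvalue to zero, and let $p$ and $m$ be the negative index and the nullity of $H$. Then $p\le k-1$, so it suffices to bound $m$ in terms of $p$.

We start from an idea of \cite{CLZ}. On the sphere, two null solutions $a,b$ have a stream function $s$ with $ds=*(a\,db-b\,da)$. The double Moutard transformation \cite{TT} concentrates negative directions at the global minima of $s$, so there are at most $p$ of them. In \cite{CLZ} this is combined with a topological argument on the space of \emph{all} pairs. In positive genus $ds$ has periods, most pairs have no stream function, and that argument is not available.

We use several successive transformations instead. At the end of a Moutard path, a nondegenerate minimum of $s$ absorbs one negative direction and becomes a \emph{marked point}, where solutions may have a simple pole. We keep these singular solutions, and introduce operators with marked points in Section~\ref{sec:marked}. If $\kappa$ is the number of marked points, one transformation lowers $m-p-\kappa$ by at most $8g$; see Sections~\ref{sec:path} and~\ref{sec:descent}.

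The next pair has to leave the existing marked points intact. At each of them this is a Schubert condition of codimension two on the Grassmannian of planes in the kernel, which has dimension $2m-4$. So there is room for about $m$ marked points. In Section~\ref{sec:upper}, a computation modulo two produces a pair that meets all these conditions, has no periods, and has more than $(m-\kappa)/12-g$ global minima. As long as $m-p-\kappa$ is large, $p$ therefore drops by a fixed factor at each step. This can happen only logarithmically many times.

Section~\ref{sec:non} proves Theorem~\ref{thm:non} by one transformation followed by a nodal count. Sections~\ref{sec:marked}--\ref{sec:non} do not rely on the results of \cite{CLZ}. Section~\ref{sec:sharp} uses the approximation results of that paper to obtain Corollary~\ref{cor:dom} and the lower bound.

\section{Operators with marked points}\label{sec:marked}

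Until Section~\ref{sec:non}, $M$ is oriented. Near a point $y$ we use a conformal coordinate $z=re^{i\theta}$ centered at $y$, and absorb the conformal factor into the potential. We allow potentials that are smooth outside a finite set $\Sigma$ and satisfy
\begin{equation}\label{eq:V}
V=O(r^{-3/2})\quad\text{at each point of }\Sigma.
\end{equation}
In particular $V\in L^{5/4}(M)$. A \emph{solution at $y$} is a germ of a real solution of $\Delta f=Vf$ on a punctured disk about $y$, growing at most like a power of $1/r$.

\begin{lemma}\label{lem:local}
A nonzero solution $f$ at $y$ has one of the forms
\[
f=r^nA(\theta)+O(r^{n+1/2}),\qquad f=c\log r+c'+O(r^{1/4}),
\]
where $n\in\mathbb Z$, $A\ne0$, $A''+n^2A=0$ and $c\neq0$. The expansions may be differentiated once. There is a solution of the form $1+O(r^{1/2})$.
\end{lemma}

\begin{proof}
For $\sigma\notin\mathbb Z$, the operator $r^{2-\sigma}\Delta r^\sigma$ has constant coefficients on the cylinder $(\log r,\theta)$ and has an integrable fundamental solution. Thus $\Delta$ has a right inverse taking $O(r^{\sigma-2})$ boundedly to $O(r^\sigma)$. Consequently, if $f=O(r^\sigma)$ and $\sigma+\frac12\notin\mathbb Z$, then $f$ is a harmonic function on the punctured disk plus $O(r^{\sigma+1/2})$.

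Start with $\sigma\in\frac14+\frac12\mathbb Z$ and raise $\sigma$ by $\frac12$ until the harmonic part has a nonzero term of degree $n\in(\sigma,\sigma+\frac12)$, counting $\log r$ as degree zero. The process stops by strong unique continuation for potentials in $L^q$, $q>1$; see \cite[Proposition~2.1]{Kok}. If no logarithm appears, one more application with $\sigma=n$ gives the stated error. Scaled interior estimates give the gradient bounds. Finally, on a small disk $f\mapsto1+\Delta^{-1}(Vf)$ is a contraction in $L^\infty$, and its fixed point is $1+O(r^{1/2})$.
\end{proof}

We call $n$ the \emph{order} of $f$. A bounded solution has gradient $O(r^{-1/2})$ and so lies in $H^1$. For two solutions, the form
\begin{equation}\label{eq:omega}
\omega(f,h)=*(f\,dh-h\,df)=r(fh_r-hf_r)\,d\theta+r^{-1}(hf_\theta-fh_\theta)\,dr
\end{equation}
is closed. Its integral around $y$ is the \emph{flux} of $f$ and $h$. Letting $r\to0$ shows that the flux vanishes if both solutions are bounded, or if their orders have positive sum. It equals $2\pi$ for the leading terms $1$ and $\log r$, and $2\int AB\,d\theta$ for the leading terms $r^{-1}A$ and $rB$.

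A \emph{frame} at $y$ consists of solutions $\psi_0,\psi_1,\psi_2$ with pairwise zero flux, where $\psi_0$ has order $0$ and $\psi_1,\psi_2$ have order $-1$ and independent leading terms. It determines the space
\begin{equation}\label{eq:L}
\cL_y=\spn\{\psi_0,\psi_1,\psi_2\}\oplus\{\text{solutions that are }O(r^2)\}.
\end{equation}

\begin{lemma}\label{lem:maximal}
Any two elements of $\cL_y$ have zero flux. Every solution $f=O(r^{-1})$ having zero flux with $\psi_0,\psi_1,\psi_2$ belongs to $\cL_y$.
\end{lemma}

\begin{proof}
The first assertion follows from the orders. For the second, subtract a combination of $\psi_1,\psi_2$ to make $f=o(r^{-1})$. The flux with $\psi_0$ excludes a logarithm, so after subtracting a multiple of $\psi_0$ we have $f=O(r)$. The fluxes with $\psi_1,\psi_2$ exclude order one.
\end{proof}

A \emph{marked operator} $H=-\Delta+V$ consists of a potential satisfying \eqref{eq:V}, a set $K\subset\Sigma$, and a space \eqref{eq:L} at each $y\in K$. For $y\notin K$, let $\cL_y$ be the space of bounded solutions at $y$. Let $\mathcal D$ be the space of smooth functions on $M\setminus\Sigma$ whose germ at each $y\in\Sigma$ lies in $\cL_y$. For $u\in\mathcal D$ we have $Hu\in C_c^\infty(M\setminus\Sigma)$. Put
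\[
E=\{u\in\mathcal D:Hu=0\},\qquad m=\dim E,\qquad \kappa=|K|,
\]
and let $p$ be the negative index of the form $\int uHu$ on $\mathcal D$. The \emph{excess} of $H$ is
\[
\delta=m-p-\kappa.
\]

To complete this form, take cutoffs $\zeta_y$ with small supports, equal to one near $y\in K$. Set
\[
\mathcal H=H^1(M)\oplus\spn\{\zeta_y\psi_{y,1},\ \zeta_y\psi_{y,2}:y\in K\}\cong H^1(M)\oplus\R^{2\kappa},
\]
and for $h$ in the first summand and $\phi$ in the second, put
\begin{equation}\label{eq:Q}
Q(h+\phi)=\int_M\bigl(|\nabla h|^2+Vh^2\bigr)+\int_M(2h+\phi)H\phi.
\end{equation}

\begin{lemma}\label{lem:form}
The form $Q$ is a compact perturbation of the inner product of $\mathcal H$. Its negative index is $p$ and its null space is $E$.
\end{lemma}

\begin{proof}
The first assertion holds because $V\in L^{5/4}$ and $H^1$ embeds compactly in $L^{10}$. The space $C_c^\infty(M\setminus\Sigma)$ is dense in $H^1(M)$, so $\mathcal D$ is dense in $\mathcal H$. Moreover,
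\[
Q(u,v)=\int_M vHu\qquad(u\in\mathcal D,\ v\in\mathcal H).
\]
For $v\in H^1$ this follows by integration by parts and density. For $v=\zeta_y\psi_{y,j}$ it follows from Green's formula and the vanishing of fluxes. Hence the index is $p$, and $E$ lies in the null space.

Conversely, let $f=h+\phi$ be a null vector. Then $Hf=0$ off $\Sigma$. Near $\Sigma$ we have $\Delta h=Vh\in L^{6/5}$, so $h$ is a bounded solution there. In particular $f$ has zero flux with $\psi_{y,0}$. The equations $0=Q(f,\zeta_y\psi_{y,j})=\int fH(\zeta_y\psi_{y,j})$ say that $f$ has zero flux with $\psi_{y,1}$ and $\psi_{y,2}$. By Lemma~\ref{lem:maximal}, $f\in E$.
\end{proof}

Thus $p$ and $m$ are finite and do not change when $\Sigma$ is enlarged. They have their usual meaning when $V$ is smooth and $K=\emptyset$.

\section{Stream functions and the Moutard path}\label{sec:path}

Let $H$ be a marked operator. We call linearly independent $a,b\in E$ a \emph{compatible pair} if
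\begin{itemize}
\item[(i)] $\omega(a,b)=ds$ for a function $s$ on $M\setminus\Sigma$;
\item[(ii)] at each $y\in K$, some nonzero combination of $a$ and $b$ is $O(r^2)$.
\end{itemize}
The \emph{stream function} $s$ satisfies
\begin{equation}\label{eq:Ds}
\Delta s=2\langle da,*db\rangle,\qquad 2\langle da,ds\rangle=a\,\Delta s.
\end{equation}
The next lemma extends \cite[Lemma~3.1]{CLZ} to marked operators.

\begin{lemma}\label{lem:min}
At every point $\nabla s=O(1)$ and $\Delta s=O(r^{-1})$, so $s$ is continuous on $M$. At a local minimum $y$, the solutions $a,b$ have the same order $d=d_y\ge1$ and independent leading terms, and $d\ge2$ if $y\in K$. Moreover,
\begin{equation}\label{eq:min}
s=s(y)+cr^{2d}+O(r^{2d+1/2}),\qquad c>0,
\end{equation}
where the remainder has gradient $O(r^{2d-1/2})$ and Laplacian $O(r^{2d-3/2})$.
\end{lemma}

\begin{proof}
By unique continuation, the germs of $a$ and $b$ at any point $y$ are independent. After a unimodular change of the pair, their leading terms are $r^nA$ and $r^{n'}B$, where either $n<n'$, or $n=n'$ and $A,B$ are independent. If $y\notin K$, then $n\ge0$. If $y\in K$, then $n\ge-1$, and $n'\ge2$ by (ii). Hence either $|n|<n'$ or $n=n'\ge1$. In both cases $n+n'\ge1$, and the first assertion follows from \eqref{eq:omega} and \eqref{eq:Ds}. Also,
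\[
\partial_rs=r^{n+n'-1}\bigl(W(\theta)+O(r^{1/2})\bigr),\qquad W=BA'-AB'.
\]
If $|n|<n'$, then $W$ has mean zero and $W'=(n'^2-n^2)AB\not\equiv0$. So $W$ takes negative values, and $y$ is not a minimum. If $n=n'=d$, then $W$ is a nonzero constant, which at a minimum must be positive. Now \eqref{eq:omega} and \eqref{eq:Ds} give \eqref{eq:min} with $c=W/(2d)$, together with the bounds on the remainder.
\end{proof}

Normalize $\min s=0$. The set $X=\{s=0\}$ is finite by \eqref{eq:min}.

\subsection{The transformation}
A \emph{triple} on an open set is $F=(f,\alpha,\beta)$ with
\[
Hf=0,\qquad d\alpha=\omega(a,f),\qquad d\beta=\omega(b,f).
\]
The constant triples are spanned by $e_1=(0,1,0)$ and $e_2=(0,0,1)$. With $\tau=1+ts$, the double Moutard transformation is
\[
V_t=V-2\Delta\log\tau,\qquad T_tF=f+\frac t\tau(a\beta-b\alpha).
\]
Off $X$ we also allow $t=\infty$, with $V_\infty=V-2\Delta\log s$ and with $t/\tau$ replaced by $1/s$. The transformation is unaffected by a unimodular change of $(a,b)$, if $(\alpha,\beta)$ is changed in the same way.

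The following identities are known (see \cite{TT} and \cite[Lemma~3.2 and (4.2)]{CLZ}). We include a short proof.

\begin{lemma}\label{lem:moutard}
Where $\tau>0$, the function $T_tF$ is a solution for $V_t$, and
\begin{equation}\label{eq:flux}
\omega(T_tF,T_tF')=\omega(f,f')-d\Bigl(\frac t\tau(\alpha\beta'-\beta\alpha')\Bigr).
\end{equation}
For finite $t$, the map $F\mapsto(T_tF,\alpha/\tau,\beta/\tau)$ is a bijection onto the triples for $V_t$ and the pair $(a/\tau,b/\tau)$. Its inverse is the same construction for this pair, with stream function $s/\tau$ and parameter $-t$.
\end{lemma}

\begin{proof}
We may assume $t\ne0,\infty$, since the case $t=\infty$ follows by passing to the limit. From $a\,d\beta-b\,d\alpha=-f\,ds$ we get $d(\tau T_tF)=\tau\,df+t(\beta\,da-\alpha\,db)$. So $\omega(\tau T_tF,\tau T_tF')$ can be expanded as if $\tau,\alpha,\beta,\alpha',\beta'$ were constants. With $D=\alpha\beta'-\beta\alpha'$, the result is $\tau^2\omega(f,f')-t\tau\,dD+tD\,d\tau$. This is \eqref{eq:flux}.

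By \eqref{eq:Ds}, $T_te_2=ta/\tau$ is a solution for $V_t$. Since $\omega(T_te_2,T_tF)$ is closed, so is $T_tF$. Formula \eqref{eq:flux} also gives $\omega(a/\tau,T_tF)=d(\alpha/\tau)$ and $\omega(b/\tau,T_tF)=d(\beta/\tau)$. The last assertion follows from $\omega(a/\tau,b/\tau)=d(s/\tau)$ and $1-ts/\tau=1/\tau$.
\end{proof}

Condition (ii) is what allows a marked point to survive the transformation.

\begin{lemma}\label{lem:transport}
Suppose that $0\le t<\infty$, or that $t=\infty$ and $y\notin X$. Then $V_t$ satisfies \eqref{eq:V} at $y$. If $y\in K$, there are triples $F_{y,j}=(\psi_{y,j},\alpha_j,\beta_j)$, independent of $t$, such that the $T_tF_{y,j}$ form a frame for $V_t$.

Let $\cL_y^t$ be the space determined by this frame if $y\in K$, and the space of bounded solutions otherwise. For a triple $F$ at $y$, $f\in\cL_y$ implies $T_tF\in\cL_y^t$. The converse holds for finite $t$.
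\end{lemma}

\begin{proof}
The bound on $V_t$ follows from Lemma~\ref{lem:min}. Every $f\in\cL_y$ extends to a triple on a punctured disk, because fluxes vanish. If $y\notin K$, then $\alpha$ and $\beta$ are bounded, and so is $T_tF$.

Let $y\in K$. We may assume $b=O(r^2)$. For $f\in\cL_y$, integration gives
\[
\alpha=O(r^{-2}),\qquad\beta=\beta(y)+O(r).
\]
Hence $T_tF=O(r^{-1})$. Choose the triples $F_{y,j}$ with $\beta_j(y)=0$. Then $T_tF_{y,j}=\psi_{y,j}+O(1)$ for $j=1,2$. For $j=0$ we have $\alpha_0=O(r^{-1})$ and $\beta_0=O(r^2)$, so $T_tF_{y,0}=\psi_{y,0}+O(r)$. By \eqref{eq:flux}, $T_t$ preserves fluxes. We therefore obtain a frame, and $T_tF\in\cL_y^t$ by Lemma~\ref{lem:maximal}.

For $0<t<\infty$, the solutions $a/\tau=T_te_2/t$ and $b/\tau=-T_te_1/t$ lie in $\cL^t_y$ and satisfy (ii). So the same argument applies to the inverse transformation, which takes the new frame back to the old one.
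\end{proof}

\subsection{The index along the path}
Lemma~\ref{lem:transport} defines marked operators $H_t$, $0\le t<\infty$, with $H_0=H$. Because of periods, their index and nullity need not be constant. The total change is controlled by a matrix pencil of bounded rank.

\begin{lemma}\label{lem:index}
We have $p(H_t)\le p+2\gamma$ for all $0\le t<\infty$. The triples on $M\setminus\Sigma$ with $f\in E$ form a space of dimension at least $m+2-2\gamma$.
\end{lemma}

\begin{proof}
Consider triples on the universal cover of $M$, with the preimage of $\Sigma$ removed, whose first component satisfies the lifted conditions $\cL_y$. Every solution satisfying these conditions extends to such a triple, since its fluxes with $a$ and $b$ vanish. The four triples
\[
e_1,\quad e_2,\quad N_1=(b,s,0),\quad N_2=(-a,0,s)
\]
are independent. Let $\sigma_1,\dots,\sigma_\gamma$ generate the deck group. Let $\mathcal U$ be the space of triples $F$ such that each $\sigma_i^*F-F$ lies in the span of these four. The coefficients of $e_1,e_2$ and those of $N_1,N_2$ define linear maps
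\[
\mathcal A,\ \mathcal B:\mathcal U\longrightarrow\R^{2\gamma}.
\]
The bijection of Lemma~\ref{lem:moutard} commutes with deck transformations and sends $e_j+tN_j$ to $e_j$. Thus $T_tF$ descends to $M$ exactly when each $\sigma_i^*F-F$ lies in the span of $e_1+tN_1$ and $e_2+tN_2$. By Lemma~\ref{lem:transport},
\[
m(H_t)+2=\dim\ker(\mathcal B-t\mathcal A).
\]
Taking $t=0$ shows that $\mathcal U$ is finite dimensional and that $\ker\mathcal A\cap\ker\mathcal B$ has dimension at least $m+2-2\gamma$. This is the second assertion.

Let $\rho\le2\gamma$ be the largest rank of $\mathcal B-t\mathcal A$, and let $\rho-j(t)$ be its rank at $t$. Some $\rho\times\rho$ minor is a nonzero polynomial of degree at most $\rho$, and it vanishes to order at least $j(t)$ at $t$. Hence $m(H_t)-j(t)$ is constant and $\sum_tj(t)\le2\gamma$.

The map $t\mapsto V_t$ is continuous into $L^{5/4}$. Using the frames $T_tF_{y,j}$, the forms \eqref{eq:Q} become a norm-continuous family on $H^1(M)\oplus\R^{2\kappa}$. By Lemma~\ref{lem:form}, $p(H_t)$ is lower semicontinuous and $p(H_t)+m(H_t)$ is upper semicontinuous. For $t$ near $t_0$ this gives
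\[
p(H_{t_0})\le p(H_t)\le p(H_{t_0})+j(t_0).
\]
So the index increases by at most $\sum_tj(t)\le2\gamma$ along the path.
\end{proof}

\section{Descent at the global minima}\label{sec:descent}

We now pass to $t=\infty$. Put $X_1=\{y\in X:d_y=1\}$ and $X_2=X\setminus X_1$. By Lemma~\ref{lem:min}, $X\cap K\subset X_2$.

\begin{proposition}\label{prop:descent}
For every compatible pair there is a marked operator $\widetilde H$, with potential $V_\infty$ and marked set $\widetilde K=(K\setminus X)\cup X_1$, such that
\begin{align}
\widetilde m&\ge m-2\gamma-2|X_2|-2|X\cap K|,\label{eq:dm}\\
\widetilde p&\le p+2\gamma-\sum_{y\in X}(2d_y-1).\label{eq:dp}
\end{align}
In particular, $\widetilde\delta\ge\delta-4\gamma$.
\end{proposition}

\begin{proof}
Enlarge $\Sigma$ so that it contains $X$.

\textbf{Step 1: The new operator.}
Since $\log r$ is harmonic, Lemma~\ref{lem:min} gives $\Delta\log s=O(r^{-3/2})$ at the points of $X$. So $V_\infty$ satisfies \eqref{eq:V}. At the points of $K\setminus X$ we use the frames of Lemma~\ref{lem:transport}.

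Let $y\in X_1$, and put $F_{y,1}=e_1$, $F_{y,2}=e_2$. Their images $-b/s$ and $a/s$ have order $-1$ and independent leading terms. Let $F_{y,0}$ be a triple with $f=1+O(r^{1/2})$ and $\alpha(y)=\beta(y)=0$. The quadratic leading terms of $a\beta-b\alpha$ and of $s$ are both alternating bilinear in the linear parts of $a$ and $b$. For the linear parts $\operatorname{Re}z$ and $\operatorname{Im}z$ they equal $r^2$ and $-r^2/2$. Therefore
\[
T_\infty F_{y,0}\longrightarrow1-2=-1\quad\text{as }r\to0.
\]
By \eqref{eq:flux}, the three images form a frame, and we mark $y$ with it. If $F$ is any triple with $f$ bounded at $y$, then $T_\infty F=O(r^{-1})$. By \eqref{eq:flux} and Lemma~\ref{lem:maximal}, it lies in the new space at $y$.

\textbf{Step 2: The nullity.}
Start with the triples on $M\setminus\Sigma$ counted in Lemma~\ref{lem:index}. At each $y\in X\cap K$ impose the two linear conditions that make $f$ bounded. Then impose $\alpha(y)=\beta(y)=0$ at each $y\in X_2$. At these points $\alpha,\beta=O(r^{d_y})$, so $T_\infty F$ is bounded. Thus $T_\infty$ maps the remaining triples into $\widetilde E$.

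If $T_\infty F=0$, then \eqref{eq:flux} with $F'=e_1,e_2$ shows that $\alpha/s$ and $\beta/s$ are constant. These two constants determine $F$. So the kernel of $T_\infty$ has dimension at most two, and \eqref{eq:dm} follows.

\textbf{Step 3: The index.}
By density, $\widetilde H$ has a negative subspace of dimension $\widetilde p$ consisting of functions
\[
u=h+\sum_{y\in\widetilde K}\zeta_y\,T_\infty(\xi_{y,1}F_{y,1}+\xi_{y,2}F_{y,2}),\qquad h\in C_c^\infty(M\setminus\Sigma).
\]
Define $u_t$ by replacing $T_\infty$ with $T_t$. By Lemma~\ref{lem:transport}, $u_t\in\mathcal D(H_t)$. We have $H_tu_t=0$ on a punctured neighborhood $U$ of $\Sigma$ that does not depend on $u$ or $t$. Outside $U$, $u_t\to u$ and $V_t\to V_\infty$ smoothly. Hence $\int u_tH_tu_t\to\int u\widetilde Hu$. For large $t$ the functions $u_t$ therefore form a negative subspace for $H_t$ of dimension $\widetilde p$.

Further negative directions concentrate at $X$, as in \cite[Lemma~3.4]{CLZ}. Fix $y\in X$, let $c,d$ be as in \eqref{eq:min}, and put $\ell=(ct)^{-1/(2d)}$. By Lemma~\ref{lem:min},
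\[
\ell^2V_t(\ell z)\longrightarrow-2\Delta\log(1+|z|^{2d})
\]
locally uniformly on $\mathbb C\setminus\{0\}$. With $\xi=\log|z|$, the limiting quadratic form is
\[
\iint\bigl(v_\xi^2+v_\theta^2-2d^2\operatorname{sech}^2(d\xi)\,v^2\bigr)\,d\xi\,d\theta.
\]
The functions $\operatorname{sech}(d\xi)e^{ij\theta}$ are eigenfunctions with eigenvalue $j^2-d^2$. Truncating those with $|j|<d$ gives a real negative subspace of $C_c^\infty(\mathbb C\setminus\{0\})$ of dimension $2d-1$. After rescaling, it is negative for $H_t$ and supported in $U$ when $t$ is large.

The subspaces for different $y$ have disjoint supports. They are orthogonal to the $u_t$ with respect to the form, because $H_tu_t=0$ on $U$. Thus $\widetilde p+\sum_X(2d_y-1)\le p(H_t)$, and Lemma~\ref{lem:index} gives \eqref{eq:dp}.

Finally, $\widetilde\kappa=\kappa+|X_1|-|X\cap K|$, and the sum in \eqref{eq:dp} is at least $|X_1|+3|X_2|$. Hence $\widetilde\delta\ge\delta-4\gamma+|X_2|-|X\cap K|\ge\delta-4\gamma$.
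\end{proof}

\section{The upper bound by a characteristic class}\label{sec:upper}

\subsection{A Borsuk--Ulam theorem with incidence conditions}
We compute in a product of projective spaces, a standard device for Grassmannians; compare \cite{Stong}.

\begin{lemma}\label{lem:BU}
Let $\pi_1,\dots,\pi_\kappa:\R^m\to\R^3$ be linear, and let $q$ be a power of two with $3q\le m-\kappa$. Let $\Theta$ be a continuous map from the oriented planes in $\R^m$ to $\R^{2q-2}$ that changes sign when the orientation is reversed. Then some plane $P$ satisfies $\Theta(P)=0$ and $P\cap\ker\pi_i\ne\{0\}$ for all $i$.
\end{lemma}

\begin{proof}
We use cohomology modulo two. Let $G$ be the Grassmannian of unoriented planes, and let $w_1,w_2$ be the Stiefel--Whitney classes of its tautological bundle. Let $\mathcal P$ be the space of tuples $(P,L_1,\dots,L_\kappa)$, where each $L_i$ is a line in $P$, and put $x_i=w_1(L_i)$. The maps $\Theta$ and $\pi_i|_{L_i}$ form a section of a vector bundle on $\mathcal P$ with top class $w_1^{2q-2}x_1^3\cdots x_\kappa^3$. It suffices to show that this class is nonzero.

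The products of distinct $x_i$ form a basis of $H^*(\mathcal P)$ over $H^*(G)$. The relation $x_i^2=w_1x_i+w_2$ gives $x_i^3=(w_1^2+w_2)x_i+w_1w_2$. So the coefficient of $x_1\cdots x_\kappa$ in the top class is
\[
w_1^{2q-2}(w_1^2+w_2)^\kappa.
\]
The pairs of orthogonal lines form a hypersurface in $\mathbb{RP}^{m-1}\times\mathbb{RP}^{m-1}$ dual to $x+y$, where $x,y$ are the two generators. On this hypersurface $w_1$ and $w_2$ pull back to $x+y$ and $xy$. It is therefore enough to show that
\[
(x+y)^{2q-1}(x^2+xy+y^2)^\kappa\ne0\quad\text{in }\mathbb F_2[x,y]/(x^m,y^m).
\]
Choose $n$ with $\kappa\le2qn<\kappa+2q$. The polynomial above divides
\[
(x+y)^{2q-1}(x^2+xy+y^2)^{2qn}=\Bigl(\sum_{i=0}^{2q-1}x^iy^{2q-1-i}\Bigr)\bigl(x^{4q}+x^{2q}y^{2q}+y^{4q}\bigr)^n.
\]
The middle coefficient of the last factor is odd, since over $\mathbb Z$ its coefficients are symmetric and add up to $3^n$. Terms with different $i$ cannot cancel, since their exponents differ modulo $2q$. Thus $x^{2qn+q}y^{2qn+q-1}$ occurs in the product. This monomial is nonzero because $2qn+q<\kappa+3q\le m$.
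\end{proof}

\subsection{A compatible pair with many global minima}
We detect the extrema with exponential weights, as in \cite[Section~5]{CLZ}. We separate them by holomorphic moments, as in the theory of $k$-regular maps \cite{CH}.

\begin{proposition}\label{prop:many}
Let $g\ge1$, and let $H$ be a marked operator with $R=m-\kappa\ge12g$. Then there is a compatible pair with $|X|>R/12-g$.
\end{proposition}

\begin{proof}
Let $q$ be the largest power of two with $3q\le R$. Then $q>R/6\ge2g$, so $n=q-1-2g\ge0$. Fix $x_0\in M$, and consider the meromorphic functions whose only pole is at $x_0$ and has order at most $n+2g-1$. By the Riemann--Roch theorem they form a space of complex dimension $n+g$, and they take arbitrary values at any $n$ distinct points of $M\setminus\{x_0\}$. Multiply a basis by a continuous function that is positive off $x_0$ and vanishes to high order at $x_0$. This gives a continuous map $\Phi:M\to\mathbb C^{n+g}$ with $\Phi(x_0)=0$, whose values at any $n$ other distinct points are linearly independent.

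All fluxes vanish on $E$, so $\omega(a,b)$ defines a class in $H^1(M;\R)\cong\R^{2g}$ for all $a,b\in E$. Consider the subspace of $\Lambda^2E$ spanned by the compatible pairs. On it, the stream function with mean zero defines a linear map into $C(M)$. Extend this map linearly to $\Lambda^2E$, and fix an inner product on $E$. For an oriented plane $P$ with positive orthonormal basis $a,b$, let $s_P$ be the image of $a\wedge b$, and set
\[
d\mu^\pm_{P,l}=\frac{e^{\pm ls_P}\,dA}{\int_Me^{\pm ls_P}\,dA},\qquad
\Theta_l(P)=\Bigl([\omega(a,b)],\ \int_M\Phi\,d(\mu^+_{P,l}-\mu^-_{P,l})\Bigr).
\]
The map $\Theta_l$ is odd in the orientation, and its target has real dimension $2g+2(n+g)=2q-2$. For $y\in K$, let $\pi_y:E\to\R^3$ give the frame coefficients in \eqref{eq:L}. Lemma~\ref{lem:BU} yields, for each $l\in\mathbb N$, a plane $P_l$ satisfying (i) and (ii) with $\Theta_l(P_l)=0$.

Conditions (i) and (ii) are closed. Along a subsequence, $P_l$ converges to a compatible plane $P$, and $\mu^\pm_{P_l,l}$ converge weakly to probability measures $\mu^\pm$. Since $s_{P_l}\to s_P$ uniformly, $\mu^+$ is supported on the global maxima of $s_P$ and $\mu^-$ on its global minima. These two sets are finite and disjoint, by Lemma~\ref{lem:min} applied to $\pm s_P$. So $\mu^+-\mu^-$ is nonzero on $M\setminus\{x_0\}$, and it annihilates $\Phi$. Its support must therefore contain at least $n+1=q-2g$ points.

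One of the two sets thus has at least $q/2-g>R/12-g$ points. Exchanging $a$ and $b$ if necessary, it is the set of minima.
\end{proof}

\begin{proof}[\bf Proof of the upper bound in Theorem~\ref{thm:main}]
We show by induction on $p$ that every marked operator on $M$ satisfies
\begin{equation}\label{eq:excess}
\delta\le100g\log(e+p/g).
\end{equation}
This is clear if $\delta\le100g$. Otherwise $R=p+\delta>p+100g$. Propositions~\ref{prop:many} and~\ref{prop:descent}, with $\gamma=2g$, give a marked operator with
\[
\widetilde\delta\ge\delta-8g,\qquad 0\le\widetilde p<p+5g-\frac R{12}<\frac{11}{12}p-\frac{10}3g.
\]
This is impossible for $p=0$. For $p>0$ we have $\widetilde p<p$ and $e+\widetilde p/g<\frac{11}{12}(e+p/g)$. The induction hypothesis gives
\[
\delta\le8g-100g\log\tfrac{12}{11}+100g\log(e+p/g).
\]
Since $100\log\frac{12}{11}>8$, this proves \eqref{eq:excess}. For a smooth operator $H$, apply \eqref{eq:excess} to $H-\lambda_k(H)$, for which $\kappa=0$ and $p\le k-1$.
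\end{proof}

\section{Non-orientable surfaces}\label{sec:non}

Now let $M$ be non-orientable. Section~\ref{sec:marked} applies unchanged, since the vanishing of a flux does not depend on the local orientation. We first prove a Courant-type estimate in which a marked point counts twice.

\begin{lemma}\label{lem:courant}
For a marked operator and an integer $j$ with $1\le j\le\kappa$ and $3j<m$, we have $2j\le p+\kappa+\gamma-1$.
\end{lemma}

\begin{proof}
Choose $0\ne u\in E$ that is $O(r^2)$ at $j$ marked points. By Lemma~\ref{lem:local}, the closure $\Gamma$ of its zero set is a finite graph, with $2|n|$ arcs at a point of order $n$. So $\chi(\Gamma)\le-j$, and by Euler's formula $M\setminus\Gamma$ has at least $2-\gamma+j$ components.

Let $c$ be constant on each component, with equal values on the two sides of every pole of $u$. There are at most $\kappa-j$ poles. The functions $cu$ therefore form a subspace of $\mathcal H$ of dimension at least $2-\gamma+2j-\kappa$. Since $c$ is constant near each pole, $Q(cu,cu)=Q(u,c^2u)=0$. By unique continuation, this subspace meets $E$ only in $\R u$. Its dimension is thus at most $p+1$.
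\end{proof}

A \emph{twisted} function is a section of the orientation line bundle. In the definition of a compatible pair, we now take $0\ne b\in E$ and a nonzero twisted solution $a$ satisfying the conditions $\cL_y$. Their germs are independent, because their lifts to the orientation cover have opposite parity. Then $s$, $\alpha$ and $T_tF$ are functions, while $\beta$ is twisted.

All the local arguments of Sections~\ref{sec:path} and~\ref{sec:descent} apply as they stand. In Lemma~\ref{lem:index} the deck group still has $\gamma$ generators, and we let them act on $\beta$ with the orientation sign. The proof is then the same. Hence Proposition~\ref{prop:descent} holds for these pairs.

\begin{proof}[\bf Proof of Theorem~\ref{thm:non}]
Let $H$ be smooth, with index $p\le k-1$ and nullity $m>\gamma+2$. Fix $x_0\in M$.

If $H$ has a nonzero smooth twisted solution, call it $a$ and mark no point. Otherwise $H$ is invertible on twisted distributions. Apply $H^{-1}$ to the two first derivatives of the Dirac mass at $x_0$. This gives twisted solutions $\psi_1,\psi_2$ of order $-1$ with independent leading terms. Their flux is zero by Green's formula. Choose a smooth local solution $\psi_0$ with $\psi_0(x_0)=1$, adjusting its gradient so that its fluxes with $\psi_1,\psi_2$ vanish. Mark $x_0$ with this frame and put $a=\psi_1$. In both cases the marked operator has index at most $p+2$ and nullity at least $m-3$.

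The functions $b\in\ker H$ that are $O(r^2)$ at $x_0$ and for which $\omega(a,b)$ is exact form a space of dimension at least $m-\gamma-2$. The primitives of these forms make up a space $\mathcal S\subset C(M)$ of dimension at least $m-\gamma-1\ge2$. Let $s$ span an extreme ray of the cone of nonnegative functions in $\mathcal S$. Then $\min s=0$, and $s$ is the stream function of a compatible pair.

Let $s'\in\mathcal S$ come from $b'$. At $y\in X$, the requirements $s'(y)=0$ and $b'=O(r^{d_y})$ amount to at most $2d_y$ linear conditions. If they hold at every $y\in X$, then $|s'|\le Cs$ by \eqref{eq:min}, and so $s'\in\R s$. Therefore
\begin{equation}\label{eq:ray}
\sum_{y\in X}2d_y\ge m-\gamma-2.
\end{equation}

Put $\nu=\sum_{X_2}(2d_y-1)\ge3|X_2|$. Proposition~\ref{prop:descent} gives $\widetilde\kappa\ge|X_1|$ and
\[
\widetilde p+\widetilde\kappa+\nu\le p+2\gamma+3,\qquad \widetilde m\ge m-2\gamma-2|X_2|-5.
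\]
Let $j\le|X_1|$ be the largest integer with $3j<\widetilde m$, and take $j=0$ if $\widetilde m=0$. The conclusion of Lemma~\ref{lem:courant} is trivial for $j=0$, so in all cases
\[
2j+\nu\le p+3\gamma+2.
\]
If $j=|X_1|$, then \eqref{eq:ray} gives $m\le\frac43(2j+\nu)+\gamma+2$. Otherwise $\widetilde m\le3j+3$, so
\[
m\le3j+2|X_2|+2\gamma+8\le\tfrac32(2j+\nu)+2\gamma+8.
\]
In either case $m\le\frac32p+\frac{13}2\gamma+11\le\frac32k+7\gamma+9$.
\end{proof}

\section{Domains and the sharpness of the leading term}\label{sec:sharp}

A symmetric matrix is \emph{well signed} on a graph if its off-diagonal entries are negative on the edges and zero elsewhere. Call it \emph{stable} if every quadratic form on its kernel is the restriction of a form supported on the vertices and edges of the graph.

We need two approximation results from \cite{CLZ}. They are stated there for plane domains and plane graphs, and the second goes back to Colin de Verdi\`ere \cite{CdV}.

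\begin{proposition}\label{prop:approx}
In each of the following cases, there is a smooth Schr\"odinger operator on $M$ with negative index $p$ and nullity $m$.
\begin{enumerate}
\item A boundary problem as in Corollary~\ref{cor:dom} has an eigenvalue of multiplicity $m$ with exactly $p$ eigenvalues below it.
\item A connected graph embedded in $M$ carries a stable well-signed matrix with negative index $p$ and nullity $m\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The proofs in \cite{CLZ} apply on $M$, as we now check.

Part (1) corresponds to \cite[Proposition~2.2(1)]{CLZ}. There the sphere serves only as a closed surface containing $\Omega$ isometrically. The resolvent approximation \cite[Lemma~2.3]{CLZ} uses that the first eigenfunction is positive and bounded. In the Neumann and Robin cases it also uses Sobolev extension and a positive lower bound for this eigenfunction. These hold under our assumptions, the last one by Hopf's lemma in the Robin case. The perturbation that restores the exact multiplicity is supported in one coordinate disk, and is constructed there for an arbitrary smooth metric. The concluding step, \cite[Lemma~2.1]{CLZ}, concerns abstract compact operators.

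For part (2), place the rooms and tubes of \cite[Lemma~7.1]{CLZ} in $M$, and use $H^1(M)$ as the form domain. The Dirichlet condition on the disk enters that proof only through a Poincar\'e inequality for functions with mean zero on every room. This inequality also holds on $M$. We obtain rescaled smooth Schr\"odinger operators whose resolvents approximate those of the matrix family uniformly. Stability gives the hypothesis of \cite[Lemma~2.1]{CLZ}, as at the start of the proof of \cite[Proposition~7.3]{CLZ}. That lemma yields the required potential.
\end{proof}

Corollary~\ref{cor:dom} follows from part (1), since our upper bounds were proved for any smooth operator with $p\le k-1$.

\begin{proof}[\bf Proof of the lower bound in Theorem~\ref{thm:main}]
Put $j=\min\{g,k-1\}$ and $n=k-1+j\ge2j$. The proof of \cite[Lemma~6.2]{CLZ} constructs a connected plane graph with a stable well-signed form
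\[
Q_0(x,y)-\sum_{i=1}^n(z_i+x_i+y_i)^2,\qquad Q_0\ge0,\quad\dim\ker Q_0=n+1.
\]
The variables $x_i,z_i,y_i$, $1\le i\le n$, sit at the vertices $a_i,s_i,b_i$ of a cycle $a_1s_1b_1a_2\cdots a_ns_nb_n$. No edge inside this cycle ends at any $s_i$ or $b_i$. No edge outside it ends at any $s_i$ or $a_i$.

For $i=1,3,\dots,2j-1$, delete the variable $z_{i+1}$ and replace the $i$th and $(i+1)$st squares by the single square
\[
(z_i+x_i+y_i+x_{i+1}+y_{i+1})^2.
\]
The new form has index $n-j=k-1$. Its kernel is again isomorphic to $\ker Q_0$, which has dimension $k+j$. It is well signed on the graph obtained by identifying $s_i$ with $s_{i+1}$ and adding the edges $a_ia_{i+1}$, $b_ib_{i+1}$ and $a_ib_{i+1}$, with parallel edges merged.

This graph embeds in genus $j$. Draw $a_ia_{i+1}$ just inside the cycle and $b_ib_{i+1}$ just outside it. These edges cut off faces $a_is_ib_ia_{i+1}$ and $b_ia_{i+1}s_{i+1}b_{i+1}$. Join the two faces by a handle, draw $a_ib_{i+1}$ and $s_is_{i+1}$ along it, and contract the latter edge.

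It remains to check stability. On the old kernel, each permitted monomial containing $z_l$, $l\in\{i,i+1\}$, is a combination of $x_l^2$, $y_l^2$ and $x_ly_l$. All other permitted monomials are still permitted. So it suffices to realize $x_ly_l$. If $\{l,l'\}=\{i,i+1\}$, then on the new kernel
\[
x_ly_l=-x_lz_i-x_l^2-x_lx_{l'}-x_ly_{l'},
\]
and every term on the right is permitted.

Proposition~\ref{prop:approx}(2) now gives an operator $H$ on $M$ with $k-1$ negative eigenvalues and nullity $k+j$. Thus $m_k(H)=k+j$.
\end{proof}

\end{document}
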